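\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemme}[theo]{Lemma}

\def\R{\mathbb R}
\def\D{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Failure of interior Lipschitz regularity for the weak solutions of the pseudo $p$-Laplacian system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the system $\sum_{i=1}^N\partial_i(|\partial_i u|^{p-2}\partial_i u)=0$ for maps $u$ with values in $\R^m$. When $m=1$ and $p\geq2$, its weak solutions are known to be locally Lipschitz, and even ${\cal C}^{1,\beta}$. We show that both statements are false for systems. In fixed dimensions and for every sufficiently large real $p$, we construct a Lipschitz solution which is not ${\cal C}^1$, and a solution whose gradient is unbounded at an interior point. Thus Uhlenbeck's theorem has no analogue for the pseudo $p$-Laplacian.
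\end{abstract}

\section{Introduction}

The subject of this paper is the interior regularity of the weak solutions $u\in W^{1,p}(B_1,\R^m)$, $B_1\subset\R^N$, of
\begin{equation}\label{eq1}
\sum_{i=1}^N\partial_i(|\partial_i u|^{p-2}\partial_i u)=0,
\end{equation}
where $|\cdot|$ is the Euclidean norm of $\R^m$. By convexity, they are the local minimizers of the orthotropic energy
$$\frac1p\int\sum_{i=1}^N|\partial_i u|^p .$$

For $m=1$ and $p\geq 2$ the theory now matches that of the usual $p$-Laplacian. After the work of Uraltseva and Urdaletova \cite{UU}, Brasco and Carlier \cite{BC}, and Bousquet, Brasco and Julin \cite{BBJ}, local Lipschitz regularity was obtained for all $p>2$ by Demengel \cite{D}, with viscosity methods. Bousquet, Brasco, Leone and Verde \cite{BBLV} gave a proof by energy methods. The continuity of the gradient was asked for in \cite{D}. It was proved in the plane by Bousquet and Brasco \cite{BB}. Very recently Guan, Liang, Wang and Zhou \cite{GLWZ}, and Lee, Ok and Stroffolini \cite{LOS}, proved ${\cal C}^{1,\beta}$ regularity in every dimension.

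For the usual $p$-Laplacian, ${\cal C}^{1,\beta}$ regularity also holds for systems, by Uhlenbeck's theorem \cite{U}. The system (\ref{eq1}) has much in common with Uhlenbeck's. It is autonomous and homogeneous, it has a single growth exponent, it is invariant under the rotations of $\R^m$, and all the components of $u$ solve the same linear scalar equation. But the proofs quoted above are scalar. As far as we know, it was not known whether vector valued solutions are Lipschitz.

For general smooth uniformly convex integrands, minimizers which are not ${\cal C}^1$ were found by Ne\v cas \cite{N}, by Hao, Leonardi and Ne\v cas \cite{HLN}, and in low dimensions by \v Sver\'ak and Yan \cite{SY1} and Mooney and Savin \cite{MS}. Minimizers which are not Lipschitz were found by \v Sver\'ak and Yan \cite{SY2}. A logarithmic example for a degenerate convex integrand is given by Strong \cite{S}. In these works the integrand is built to fit a chosen singular map. Here the integrand is prescribed.

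Our result on (\ref{eq1}) comes from a more precise one, in seven variables $X=(x,z)\in\R^6\times\R$, for systems of the form
\begin{equation}\label{eq2}
\sum_{i=1}^n\partial_{v_i}\big(|\partial_{v_i}u+c_i|^{p-2}(\partial_{v_i}u+c_i)\big)+\partial_z(|\partial_zu|^{p-2}\partial_zu)=0,
\qquad \partial_{v}=v\cdot\nabla_x .
\end{equation}

\begin{theo}\label{th1}
There exist $n$ and $p_0$ such that, for every real $p\geq p_0$, one can find $v_1,\dots,v_n$ spanning $\R^6$ and $c_1,\dots,c_n\in\R^{21}$ for which (\ref{eq2}) has the following two solutions with values in $\R^{21}$.

1) A solution of class ${\cal C}^2$ in a punctured neighbourhood of $0$, tending to $0$ at $0$, such that for some $c,C>0$ and small $|X|$, $|z|$,
$$|Du(X)|\leq C\Big(\log\frac1{|X|}\Big)^{1/p},\qquad |u(0,z)|\geq c\,|z|\Big(\log\frac1{|z|}\Big)^{1/p}.$$

2) A nonlinear solution which is independent of $z$, positively homogeneous of degree one, and smooth for $x\neq0$.
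\end{theo}

\begin{theo}\label{th2}
There exist $N_0$ and $p_0$ such that the following holds for every real $p\geq p_0$, every $N\geq N_0$ and every $m\geq21$.

1) The system (\ref{eq1}) has a continuous weak solution in $B_1$ such that, for some $c>0$ and all small $t>0$,
$$|u(te_N)-u(0)|\geq c\,t\Big(\log\frac1t\Big)^{1/p}.$$
In particular $u$ is not Lipschitz in any neighbourhood of $0$.

2) It has a Lipschitz weak solution in $\R^N$ which is not differentiable at $0$.
\end{theo}

The mechanism is as follows. For large $p$, the constants $c_i$ allow the first part of (\ref{eq2}) to approximate integrands made of exponentials. Some of these integrands have the map of \cite{HLN} as a singular minimizer. From this map, viewed as a cylinder in $\R^7$, we obtain by bifurcation a homogeneous solution $U(x,z)$ of a model system, with an isolated singularity. We then add one more component, close to $\Lambda z$ with $\Lambda$ large. The variation of $|\partial_zU|^2$ forces $\Lambda^p$ to increase by about the same amount from each scale to the next smaller one. The growth of $\Lambda$ affects $U$, to leading order, only through a dilation of the variable $z$, so the process never stops.

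The constants $p_0$ and $N_0$ are not explicit, and we do not know whether such examples exist for every $p>2$. Our solutions belong to $W^{1,q}$ for all $q<\infty$, so we also leave open whether the higher integrability theorem of \cite{BC} holds for systems.

\medskip

Section 2 contains the linear theory that we need, and the deduction of Theorem \ref{th2} from Theorem \ref{th1}. Section 3 contains the proof of Theorem \ref{th1}.

\section{Homogeneous solutions and weak solutions}
\subsection{About systems with homogeneous coefficients}

{\em Notations: ``Homogeneous'' means positively homogeneous. ``Even'' and ``odd'' refer to the last variable of $X\in\R^d$, unless another variable is named. Given $T_0\geq1$, we put $T=T_0+\log(1/|X|)$. For $f$ defined on $\overline{B_1}\setminus\{0\}$ we set
$$\|f\|_{j,e,a}=\sup_{0<\rho\leq1}\Big(T_0+\log\frac1\rho\Big)^a\,\big\|\rho^{-e}f(\rho\,\cdot)\big\|_{{\cal C}^{j,1/2}(\{1/2\leq|X|\leq1\})}.$$
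Functions of $T$ are regarded as functions of $X$.}

\medskip

Let $L=\dv({\cal A}D\,\cdot)$ be a linear system on $\R^d\setminus\{0\}$. We assume that ${\cal A}$ is smooth, homogeneous of degree $0$, symmetric and positive definite on matrices.

\begin{defi}
A number $\lambda\in\mathbb C$ is an exponent of $L$ if $L(|X|^\lambda w)=0$ for some nonzero complex valued map $w$ on $S^{d-1}$. It is simple if the solutions of the form $|X|^\lambda\sum_j(\log|X|)^jw_j$ form a space of dimension one. If $L$ commutes with the reflection in the last variable, even and odd exponents are defined by restricting to even and odd maps.
\end{defi}

We use the following classical facts \cite{K,LM}. They also hold within the even and odd classes.
\begin{itemize}
\item For each $\lambda$, the operator $w\mapsto L(|X|^\lambda w)|_{S^{d-1}}$ is elliptic of index zero. Each vertical strip of finite width contains finitely many exponents.
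\item If no exponent has real part $\delta$, then $L$ is an isomorphism from the space defined by $\sum_{j\leq2}\int|X|^{2(j-\delta)-d}|D^jV|^2<\infty$ onto the space defined by $\int|X|^{2(2-\delta)-d}|f|^2<\infty$.
\item If $f$ has compact support in $\R^d\setminus\{0\}$, the solutions for two such values of $\delta$ differ by a sum of solutions $|X|^\lambda\sum_j(\log|X|)^jw_j$, with $\re\lambda$ between these values.
\end{itemize}

If $L(|X|^\lambda w)=0$ and $|\re\lambda|\leq1$, Caccioppoli's inequality on an annulus gives
\begin{equation}\label{cacc}
|\lambda|\,\|w\|_{L^2}+\|\nabla w\|_{L^2}\leq C\|w\|_{L^2},
\end{equation}
where $C$ depends only on $d$ and the ellipticity constants. By compactness, the absence of exponents on the line $\re\lambda=1$, or on the line $\re\lambda=-1$, is stable under small perturbations of ${\cal A}$.

\begin{lemme}\label{lemlin}
Let $0\leq a\leq2$, and consider maps $f$ with $\|f\|_{0,-1,a}<\infty$.

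1) Suppose that $L$ has no even exponent of real part $1$. There is a linear map $f\mapsto V$ on even maps such that $LV=f$ in $B_1\setminus\{0\}$ and
$$\|V\|_{2,1,a}\leq C\|f\|_{0,-1,a}.$$

2) Suppose that $L$ is scalar, that $LX_d=0$, and that $1$ is a simple odd exponent and the only odd exponent of real part $1$. There is a linear map $f\mapsto(k,W)$ on odd functions, with $k=k(T)$ and $W$ odd, such that
$$L\big(K(T)X_d+W\big)=f,\quad K'=k,\qquad \|k\|_{1,0,a}+\|W\|_{2,1,a}\leq C\|f\|_{0,-1,a}.$$

The constant $C$ does not depend on $T_0$. On bounded sets, these maps are continuous for locally uniform convergence.
\end{lemme}

\begin{proof}
Let $\|f\|_{0,-1,a}=1$. Extend $f$ across the unit sphere by reflection in $\log|X|$. With a partition of unity, write $f=\sum_{j\geq0}f_j$ in $B_1\setminus\{0\}$, where $f_j$ is supported in $|\log(1/|X|)-j|\leq1$. Choose $\delta>0$ so that no exponent satisfies $0<|\re\lambda-1|\leq\delta$. Let $V_j^\pm$ be the solutions of $LV=f_j$ for the weights $1\pm\delta$. By scaling and interior Schauder estimates, the ${\cal C}^{2,1/2}$ norm of $e^{t}V_j^\pm(e^{-t}\cdot)$ on the unit annulus is at most
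$$C(T_0+j)^{-a}e^{\mp\delta(t-j)}.$$

In case 1), $V_j^+=V_j^-$, so the bound holds with $e^{-\delta|t-j|}$. We take $V=\sum V_j^+$.

In case 2), $V_j^--V_j^+=a_jX_d$ with $|a_j|\leq C(T_0+j)^{-a}$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then $W_j=V_j^--a_j\chi(T-T_0-j)X_d$ satisfies the bound with $e^{-\delta|t-j|}$. We take $W=\sum W_j$ and $k=\sum a_j\chi'(T-T_0-j)$.

The estimates follow from $\sum_j(T_0+j)^{-a}e^{-\delta|t-j|}\leq C(T_0+t)^{-a}$ for $t\geq0$. The continuity holds term by term, and the series converge uniformly on compact sets.
\end{proof}

\subsection{Solutions of (\ref{eq2}) give weak solutions of (\ref{eq1})}

Assume Theorem \ref{th1}, and put $N_0=n+1$. If $u$ is one of the two solutions of (\ref{eq2}), define
$$\tilde u(y_1,\dots,y_n,z)=u\Big(\sum_iy_iv_i,\,z\Big)+\sum_iy_ic_i .$$
Then $\partial_{y_i}\tilde u=\partial_{v_i}u+c_i$. Hence $\tilde u$ is a classical solution of (\ref{eq1}), near the origin in case 1) and everywhere in case 2), outside a linear subspace $Z$ of codimension $7$ or $6$. Its gradient grows at most logarithmically near $Z$, so $\tilde u\in W^{1,q}_{loc}$ for all $q<\infty$. Cutting off a test function near $Z$ shows that $\tilde u$ is a weak solution across $Z$.

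In case 1) the lower bound on the $z$-axis is unchanged, and a dilation gives a solution in $B_1$. In case 2), $\tilde u$ is Lipschitz and homogeneous of degree one. It is nonlinear because the $v_i$ span $\R^6$, so it is not differentiable at $0$. Larger $N$ and $m$ are obtained by adding idle variables and zero components. This proves Theorem \ref{th2}.

\section{Proof of Theorem \ref{th1}}
\subsection{Material for the proofs}

Let $\Sigma$ be the space of symmetric $6\times6$ matrices with trace zero, with the Hilbert--Schmidt product. It has dimension $20$, and we identify $\R^{21}$ with $\Sigma\times\R$. The letter $P$ denotes a linear map from $\R^6$ to $\Sigma$. Functions of $P$ carry the ${\cal C}^\infty_{loc}$ topology. Let ${\cal K}$ be the closure of the set of finite sums
\begin{equation}\label{cone}
F(P)=\frac12|P|^2+\sum_i\omega_i\exp(\hat c_i\cdot P\hat v_i),\qquad \omega_i>0,\ \hat v_i\in\R^6,\ \hat c_i\in\Sigma,\ |\hat c_i|=1 .
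\end{equation}
The set ${\cal K}$ is convex, and it is stable under $F\mapsto h^{-2}F(h\,\cdot)$ for $h>0$. Our model system, for $U:\R^7\to\Sigma$, is
\begin{equation}\label{model}
\dv_xF'(D_xU)+\partial_z^2U=0 .
\end{equation}
Its linearization at $U$ is ${\cal L}=\dv_x(F''(D_xU)D_x\,\cdot)+\partial_z^2$. We write $x=s\theta$ with $s=|x|$, and
$$Y(\theta)=\theta\otimes\theta-\tfrac16I,\qquad |Y|^2=\tfrac56 .$$

\medskip
\noindent{\bf Claims.} {\em There exists $F\in{\cal K}$ with the following properties.

{\rm(C1)} For some $h>0$, the map $U_*=hsY$ solves $\dv F'(DU_*)=0$ in $\R^6\setminus\{0\}$, and ${\cal L}_*=\dv(F''(DU_*)D\,\cdot)$ has no exponent of real part $1$.

{\rm(C2)} The system (\ref{model}) has an even solution $U$, smooth in $\R^7\setminus\{0\}$ and homogeneous of degree one, for which ${\cal L}$ has no even exponent of real part $1$.

{\rm(C3)} This solution satisfies $\displaystyle\int_{S^6}z\,\partial_z|\partial_zU|^2>0$.}

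\subsection{The claims imply Theorem \ref{th1}}

{\em Step 1: choice of the $v_i$ and $c_i$.} By (C1) and (C2), the linearized operators are invertible on maps homogeneous of degree one (even ones, in the second case). We apply the implicit function theorem in H\"older spaces on the spheres. Both solutions persist, and vary continuously, under any small smooth perturbation of $F$ on a ball containing the ranges of their gradients. The first solution stays nonlinear, and the second still satisfies (C2) and (C3). We may therefore assume that $F$ is a finite sum (\ref{cone}).

For $b\in\R^6$ define
$$F_p(P,b)=\frac{p^{1-p}}2\sum_{j=1}^6\sum_\pm\big|(Pe_j,\,b_j\pm p)\big|^p+\sum_i\omega_i\Big|\Big(\hat c_i+\frac{P\hat v_i}p,\,\frac{b\cdot\hat v_i}p\Big)\Big|^p .$$
This has the form $\frac1p\sum_{i=1}^n|(Pv_i,b\cdot v_i)+c_i|^p$, with $n$ independent of $p$ and with $v_i$ spanning $\R^6$. The corresponding system (\ref{eq2}) is
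\begin{equation}\label{eqp}
\dv_xF_p'(D_xu)+\partial_z(|\partial_zu|^{p-2}\partial_zu)=0 .
\end{equation}
The function $F_p$ is even in $b$, and it is smooth on any given bounded set when $p$ is large. As $p\to\infty$,
\begin{equation}\label{limp}
F_p(P,0)-6p\to F(P),\qquad \frac1{p-1}D_b^2F_p(P,0)\to I,
\end{equation}
locally uniformly with all derivatives.

So for large $p$ the two solutions persist for the integrand $F_p(\cdot,0)$. We keep the names $U_*$, $U$ and ${\cal L}$. Since $F_p$ is even in $b$, the map $(U_*,0)$ solves (\ref{eqp}). This is part 2) of the theorem.

\medskip
{\em Step 2: a corrector.} In the rest of this subsection the variables of $U$ are called $X=(x,\zeta)$. Let
$$L_0=\dv_x\big(D_b^2F_p(D_xU,0)\nabla_x\,\cdot\big)+(p-1)\partial_\zeta^2 .$$
Then $L_0\zeta=0$, and $L_0/(p-1)\to\Delta$ by (\ref{limp}). For $\Delta$, the only odd exponent of real part $1$ is $1$, and it is simple. The total multiplicity of the exponents inside a small circle around $1$ is stable under perturbation \cite{GS}. Together with (\ref{cacc}), this shows that Lemma \ref{lemlin} 2) applies to $L_0$ for large $p$.

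We have $\Delta(T\zeta)=-7\zeta/|X|^2$. Consider the pairs $(c,W)$, where $c\in\R$ and $W$ is odd, homogeneous of degree one and orthogonal to $\zeta$ on $S^6$. In H\"older spaces on $S^6$, the map $(c,W)\mapsto\Delta(cT\zeta+W)$ is an isomorphism onto the odd functions homogeneous of degree $-1$. The preimage of $-\partial_\zeta|\partial_\zeta U|^2$ satisfies
$$7c\int_{S^6}\zeta^2=\int_{S^6}\zeta\,\partial_\zeta|\partial_\zeta U|^2 .$$
By (C3) and perturbation, for large $p$ there are $c_0>0$ and a smooth odd $W_0$, homogeneous of degree one, with
\begin{equation}\label{corr}
L_0(c_0T\zeta+W_0)=-\tfrac{p-2}2\,\partial_\zeta|\partial_\zeta U|^2 .
\end{equation}
This determines $p_0$. We now fix $p\geq p_0$. The constants below may depend on $p$, but not on $T_0$, which is large.

\medskip
{\em Step 3: the ansatz.} Let ${\cal B}$ be the set of triples $(V,\tilde k,\tilde W)$ such that $V$ is even with values in $\Sigma$, $\tilde k=\tilde k(T)$, $\tilde W$ is scalar and odd, and
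$$\|V\|_{2,1,3/4}\leq1,\qquad\|\tilde k\|_{1,0,1}\leq1,\qquad\|\tilde W\|_{2,1,1}\leq1 .$$
Given such a triple, define $\kappa(T)$, $k(T)$ and $W$ by
$$\kappa'=\frac p2\,k,\qquad k=\frac{c_0}\kappa+\tilde k,\qquad\kappa(T_0)=\sqrt{pc_0T_0},\qquad W=\frac{W_0}\kappa+\tilde W .$$
Since $(\kappa^2)'=pc_0+p\kappa\tilde k$, a continuity argument gives
\begin{equation}\label{kappa}
\tfrac12pc_0T\leq\kappa^2\leq2pc_0T\qquad\hbox{for all }T\geq T_0 .
\end{equation}
Put $\Lambda=\kappa^{2/p}$ and $\mu=\Lambda^{(p-2)/2}$, so that $\Lambda\mu=\kappa$ and $\Lambda'/\Lambda=k/\kappa$. We write $O(T^{-a})$ for a quantity whose norm $\|\cdot\|_{1,0,a}$ is bounded uniformly on ${\cal B}$. Thus $k=O(T^{-1/2})$ and $\mu'/\mu=O(T^{-1})$.

Make the change of variables $z=\mu(T)\zeta$. For fixed $x$ it is increasing in $\zeta$. It maps $B_1$ homeomorphically onto a neighbourhood of $0$, and it is a ${\cal C}^2$ diffeomorphism away from $0$. The derivatives in the variables $(x,z)$ become $\D_x$ and $\mu^{-1}\D_\zeta$, where
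$$\D=(\D_x,\D_\zeta)=D_X+O(T^{-1})\,\partial_\zeta .$$
We look for a solution of (\ref{eqp}) in the form
\begin{equation}\label{ansatz}
u(x,z)=\big((U+V)(X),\,w\big),\qquad w=\Lambda z+W=\kappa\zeta+W .
\end{equation}
Since $\D_xz=0$ and $\D_\zeta z=\mu$, we have $\D w=\kappa e_7+g$, where
$$g=k\zeta\,\D T+\D W=k\zeta\nabla T+\nabla W+O(T^{-3/2}),\qquad g=O(T^{-1/2}).$$
Hence $|\partial_zu|^{p-2}=\mu^2J$, with
$$J=\Big(\Big(1+\frac{g_7}\kappa\Big)^2+\frac{|\D_\zeta(U+V)|^2}{\kappa^2}\Big)^{\frac{p-2}2}=1+O(T^{-1}).$$
The last term of (\ref{eqp}) is $\mu^{-1}\D_\zeta(\mu J\D_\zeta u)$.

\medskip
{\em Step 4: the errors.} By evenness in $b$, $D_PF_p(P,b)$ differs from $D_PF_p(P,0)$ by a term quadratic in $b$. Since $U$ solves the model system, the $\Sigma$-component of the left hand side of (\ref{eqp}) is
\begin{equation}\label{R1}
{\cal L}V+R_1,\qquad\|R_1\|_{0,-1,1}\leq C .
\end{equation}

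For the last component, $D_bF_p(P,b)$ differs from $D_b^2F_p(P,0)b$ by a term cubic in $b$. We obtain
\begin{align*}
D_bF_p(\D_xu)&=D_b^2F_p(D_xU,0)(k\zeta\nabla_xT+\nabla_xW)+O(T^{-5/4}),\\
J(\kappa+g_7)&=\kappa+(p-1)g_7+\frac{p-2}{2\kappa}|\partial_\zeta U|^2+O(T^{-5/4}),\\
\mu^{-1}\D_\zeta(\mu\kappa)&=(p-1)k\,\D_\zeta T .
\end{align*}
Let $K'=k$. Up to an error bounded in $\|\cdot\|_{0,-1,5/4}$, the last component of the left hand side of (\ref{eqp}) is therefore
$$L_0(K\zeta+W)+\frac{p-2}{2\kappa}\,\partial_\zeta|\partial_\zeta U|^2 .$$
Now $(1/\kappa)'=O(T^{-3/2})$. So the terms $c_0/\kappa$ in $k$ and $W_0/\kappa$ in $W$ contribute $\kappa^{-1}L_0(c_0T\zeta+W_0)$, up to an error of the same kind. By (\ref{corr}), the last component is
\begin{equation}\label{R2}
L_0(\tilde K\zeta+\tilde W)+R_2,\qquad\tilde K'=\tilde k,\qquad\|R_2\|_{0,-1,5/4}\leq C .
\end{equation}

\medskip
{\em Step 5: the fixed point.} The map $R_1$ is even and $R_2$ is odd. Apply the two parts of Lemma \ref{lemlin} to $-R_1$ and $-R_2$. By (\ref{R1}) and (\ref{R2}), this produces a new triple whose norms, in the definition of ${\cal B}$, are at most $CT_0^{-1/4}$. For large $T_0$ we have thus defined a map from ${\cal B}$ to itself.

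The set ${\cal B}$ is convex and compact in ${\cal C}^2_{loc}\times{\cal C}^1_{loc}\times{\cal C}^2_{loc}$, and the map is continuous for this topology. By the Schauder--Tychonoff theorem it has a fixed point. The corresponding map (\ref{ansatz}) solves (\ref{eqp}) away from the origin.

This solution satisfies $|Du|\leq C\Lambda$, and $w(0,z)=\Lambda z\,(1+o(1))$ as $z\to0$. By (\ref{kappa}), $\Lambda$ is comparable to $T^{1/p}$. Moreover $T\sim\log(1/|(x,z)|)$ at the origin. This is part 1) of Theorem \ref{th1}.

\subsection{A family of invariant integrands}

The group $O(6)$ acts on $\R^6$, and on $\Sigma$ by conjugation. For $f\in{\cal C}^\infty(\Sigma)$ define the invariant integrand
$$\langle f\rangle(P)=\int_{O(6)}f\big(g^{-1}(Pge_1)g\big)\,dg .$$
Let ${\cal V}$ be the space of all the $\langle f\rangle$. Let ${\cal V}_+$ consist of those for which $f$ is a finite positive combination of exponentials of linear forms. Then ${\cal K}+{\cal V}_+\subset{\cal K}$. The span of ${\cal V}_+$ is dense in ${\cal V}$, since the exponentials span a dense subspace of ${\cal C}^\infty(\Sigma)$. From now on, all integrands belong to $\frac12|P|^2+{\cal V}$.

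The stabilizer of $\theta$ fixes only the multiples of $Y(\theta)$ in $\Sigma$. So the equivariant maps are the maps $U=\varphi(s,z)Y(\theta)$. For them $D_xU=P_{\alpha,\beta,\theta}$, with $\alpha=\varphi_s$, $\beta=\varphi/s$ and
$$P_{\alpha,\beta,\theta}\,v=\alpha(\theta\cdot v)Y+\beta(\theta\otimes v'+v'\otimes\theta),\qquad v'=v-(\theta\cdot v)\theta .$$
Put $\hat F(\alpha,\beta)=\frac65F(P_{\alpha,\beta,\theta})$. For $F=\frac12|P|^2$ this is $\frac12\alpha^2+6\beta^2$. For $F=\langle f\rangle$ it is the mean of $\frac65f(P_{\alpha,\beta,\theta}e_1)$ over $\theta\in S^5$. The left hand side of (\ref{model}) is again equivariant, so (\ref{model}) reduces to
\begin{equation}\label{red}
\partial_s\hat F_\alpha+\frac{5\hat F_\alpha-\hat F_\beta}s+\varphi_{zz}=0 .
\end{equation}
Thus $U_*=hsY$ is a solution exactly when $h$ is a zero of
$$\delta_F(h)=(\hat F_\beta-5\hat F_\alpha)(h,h).$$
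At such a zero we set
$$a=\hat F_{\alpha\alpha}(h,h),\qquad\nu=-\delta_F'(h)/a .$$
Linearizing (\ref{red}), we find that ${\cal L}_*(s^{1-\gamma}Y)=0$ if and only if
\begin{equation}\label{roots}
\gamma^2-6\gamma+\nu=0 .
\end{equation}
The bifurcation will occur at $\nu=8$, where the roots are $2$ and $4$.

\begin{prop}\label{propfam}
There is a segment $F_\tau=(1-\tau)F_0+\tau F_1$ of real analytic integrands in ${\cal K}$ such that $h=1$ is the first positive zero of each $\delta_{F_\tau}$. Moreover, for some $\tau_0\in(0,1)$, $\nu(F_{\tau_0})=8$ and $\frac d{d\tau}\nu(F_\tau)>0$ at $\tau_0$.
\end{prop}

\begin{proof}
Let $G_1=\langle\exp(Y(e_1)\cdot)\rangle$. With $t=\theta\cdot e_1$, we have
$$Y(e_1)\cdot P_{\alpha,\beta,\theta}e_1=\alpha\xi+\beta\eta,\qquad\xi=t(t^2-\tfrac16),\quad\eta=2t(1-t^2).$$
On $[-1,1]$, the function $\xi+\eta=t(\frac{11}6-t^2)$ has the unique maximum point $t_0=\sqrt{11/18}$. There $\xi=4t_0/9$ and $\eta=7t_0/9$. Let $M(h)=\hat G_1(h,h)$. As $h\to\infty$, the weight $e^{h(\xi+\eta)}$ concentrates at $t_0$, and so
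$$\frac{\delta_{G_1}}M\to-\frac{13t_0}9,\qquad\frac{\delta_{G_1}'}M\to-\frac{143t_0^2}{81},\qquad\frac{(\hat G_1)_{\alpha\alpha}(h,h)}M\to\frac{16t_0^2}{81}.$$
Hence $\rho(h)=-\delta_{G_1}(h)/(7h)$ tends to infinity and is increasing for large $h$. It is bounded near $0$.

Take $h_1$ large and $F_1=\frac12|P|^2+G_1/\rho(h_1)$. Then $\delta_{F_1}(h)=7h(1-\rho(h)/\rho(h_1))$, whose first positive zero is $h_1$. As $h_1\to\infty$, the value of $\nu$ at this zero tends to $143/16>8$. We fix $h_1$ so that $\nu>8$.

Next let $G_2=\langle\exp|\cdot|^2\rangle$. It is a Gaussian average of exponentials, so it lies in the closure of ${\cal V}_+$. Up to a positive constant, $\delta_{G_2}(h)$ is the mean of
$$h\,\big(2(1-t^2)-\tfrac{25}6t^2\big)\exp\big(h^2(\tfrac56t^2+2(1-t^2))\big).$$
The last two factors decrease with $t^2$, and the first of them has mean $35/36$. Chebyshev's integral inequality gives $\delta_{G_2}(h)\geq c\,h\,e^{5h^2/6}$. Therefore $-\delta_{F_1}/\delta_{G_2}$, which is negative near $0$ and tends to $0$ at infinity, attains a positive maximum $\omega$. Let $F_0=F_1+\omega G_2$. Then $\delta_{F_0}\geq0$ on $(0,\infty)$, and it has a first positive zero $h_0$, at which $\nu=0$.

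Replace $F_i$ by $h_i^{-2}F_i(h_i\,\cdot)$. This moves both first zeros to $1$ and does not change $\nu$. With obvious notation, $\nu(F_\tau)=\tau a_1\nu_1/((1-\tau)a_0+\tau a_1)$. This function has positive derivative and goes from $0$ to $\nu_1>8$.
\end{proof}

For $F$ near $F_{\tau_0}$, the function $\delta_F$ has a unique zero $h=h(F)$ near $1$. The objects $U_*$, ${\cal L}_*$, $a$ and $\nu$ will refer to this zero. For small $G\in{\cal V}$, the implicit function theorem gives $\tau(G)$ near $\tau_0$ such that
$$F[G]:=F_{\tau(G)}+G\qquad\hbox{satisfies}\qquad\nu(F[G])=8 .$$
To stay in ${\cal K}$ we must take $G\in{\cal V}_+$. The next lemma lets us test generic properties with perturbations of either sign.

\begin{lemme}\label{lempos}
Let $\Psi$ be continuous, and not identically zero, on a convex open neighbourhood of $0$ in ${\cal V}$. Suppose that $\Psi$ is real analytic along each finite dimensional subspace of the span of ${\cal V}_+$. Then $\Psi(G)\neq0$ for arbitrarily small $G\in{\cal V}_+$.
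\end{lemme}

\begin{proof}
By density, $\Psi(\sum t_iG_i)\neq0$ for some $G_1,\dots,G_j\in{\cal V}_+$ and some $t\in\R^j$. This analytic function of $t$ has a convex domain. So it cannot vanish on an open set $\{0<t_i<\varepsilon\}$.
\end{proof}

\subsection{Proof of (C1)}

We call a map {\em transverse} if its average under the action of $O(6)$ is zero. The operators ${\cal L}_*$, and ${\cal L}$ when $U$ is equivariant, preserve the splitting into equivariant and transverse maps.

\begin{prop}\label{propcyl}
There are arbitrarily small $G^\sharp\in{\cal V}_+$ such that, for $F^\sharp=F[G^\sharp]$, the operator ${\cal L}_*$ has no nonzero transverse solution $s^\lambda w(\theta)$ with $\re\lambda=\pm1$.
\end{prop}

By (\ref{cacc}) this property persists near $F^\sharp$. By (\ref{roots}) the equivariant exponents stay near $-1$ and $-3$. So (C1) will hold for all $F$ near $F^\sharp$.

\begin{proof}
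{\em Reduction to finite dimensions.} The isotypic components of $L^2(S^5,\Sigma)$ are finite dimensional and mutually orthogonal, and ${\cal L}_*$ preserves them. By (\ref{cacc}) and the compactness of $H^1\subset L^2$, only finitely many of them can contain a solution with $\re\lambda=\pm1$, uniformly for small $G$. Let $H$ be the sum of the nontrivial ones among these.

On $H$, the operator $w\mapsto{\cal L}_*(s^\lambda w)|_{S^5}$ is a real matrix polynomial $M(\lambda)$ of degree two, with positive definite leading coefficient. Let $\chi=\det M$, and let
$$\Psi(G)={\rm Res}\big(\chi(\lambda),\chi(2-\lambda)\big)\;{\rm Res}\big(\chi(\lambda),\chi(-2-\lambda)\big),$$
where ${\rm Res}$ is the resultant. Then $\Psi(G)\neq0$ means that no two roots of $\chi$, equal or not, have sum $\pm2$. Since $\chi$ is real, this excludes roots of real part $\pm1$. By Lemma \ref{lempos}, it suffices to prove that $\Psi\not\equiv0$.

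\medskip
{\em Admissible changes of the Hessian.} In this step $U_*=sY$, and $P_0=DU_*(e_6)$. Let $\Gamma$ be the image of $S^5$ under
$$\theta\mapsto\partial_1U_*(\theta)=\theta\otimes e_1+e_1\otimes\theta-t\,\theta\otimes\theta-\tfrac t6I,\qquad t=\theta\cdot e_1 .$$
This matrix has the eigenvalue $-t/6$ with multiplicity at least $4$, so it determines $t$. It maps $e_1$ to $(1-t^2)\theta+\frac56te_1$, so it also determines $\theta$. For $v',e\perp\theta$ we have
\begin{equation}\label{hess}
D^2U_*(\theta)(v',e)=v'\otimes e+e\otimes v'-(v'\cdot e)(\theta\otimes\theta+\tfrac16I),
\end{equation}
while $D^2U_*(\theta)(\theta,\cdot)=0$. Hence $\Gamma$ is an embedded submanifold near $\partial_1U_*(\theta)$ whenever $\theta\neq\pm e_1$.

Let ${\cal W}$ be the set of quadratic forms $\langle f\rangle''(P_0)$, where $f'=0$ on $\Gamma$. Such $f$ satisfy $\langle f\rangle'(P_0)=0$. The set ${\cal W}$ is a finite dimensional vector space, hence closed. Let $v=v_6e_6+v'$ with $0\neq v'\perp e_6$, and let ${\bf n}\in\Sigma$ satisfy
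\begin{equation}\label{normal}
2\,{\bf n}v'\cdot e=(v'\cdot e)\,{\bf n}_{66}\qquad\hbox{for all }e\perp e_6 .
\end{equation}
We claim that ${\cal W}$ contains the average of $({\bf n}\cdot Pv)^2$ under the stabilizer $O(5)$ of $e_6$.

Indeed, assume $|v|=1$ and choose $g\in O(6)$ with $ge_1=v$. By (\ref{hess}) and (\ref{normal}), $g^{-1}{\bf n}g$ is normal to $\Gamma$ at the point $\partial_1U_*(g^{-1}e_6)$. Near that point, take a smooth function $\phi$ which vanishes on $\Gamma$ and has gradient $g^{-1}{\bf n}g$ at the point. Let $f=\rho\phi^2$, where $\rho\geq0$ is a cut-off function. As the support of $\rho$ shrinks to the point, $\langle f\rangle''(P_0)$, suitably normalized, converges to the stated average.

We use this three times. The matrices ${\bf n}=e_1\otimes e_6+e_6\otimes e_1$ and ${\bf n}=e_1\otimes e_2+e_2\otimes e_1$ satisfy (\ref{normal}) with $v=e_6+\varepsilon e_3$. Let $\varepsilon\to0$. These two matrices lie in the two irreducible $O(5)$-components of $Y(e_6)^\perp$. Hence ${\cal W}$ contains
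$$q_1(P)=|\Pi Pe_6|^2,$$
where $\Pi$ denotes the orthogonal projection onto $Y^\perp$. The choice $v=e_1$, ${\bf n}={\rm diag}(1,-\frac34,-\frac34,-\frac34,-\frac34,2)$ gives a form $q_2\geq0$ in ${\cal W}$. For any scalar function $\phi(x)$, it satisfies
$$q_2\big(D(\phi Y)(e_6)\big)=\tfrac45\sum_{j\leq5}|\partial_j\phi(e_6)|^2 .$$

\medskip
{\em The resultant is not identically zero.} Take $G$ depending linearly on $(t_1,t_2)$, with $G'(P_0)=0$ and $G''(P_0)=t_1q_1+t_2q_2$. Both forms vanish on the plane of the $P_{\alpha,\beta,e_6}$. So $h=1$ and $\nu$ are unchanged, and $\tau(G)=\tau_0$. Then
$$M(\lambda)=M_0(\lambda)+t_1\lambda(\lambda+4)\Pi+t_2M_2(\lambda),$$
and $\Psi$ is a polynomial in $(t_1,t_2)$. We may test this polynomial at large values.

As $t_1\to\infty$, the polynomial $t_1^{-{\rm rank}\,\Pi}\chi$ converges, with no loss of degree, to a power of $\lambda(\lambda+4)$ times the determinant of the compression of $M$ to $\ker\Pi$. This kernel is spanned by maps $\phi Y$, where $\phi$ is a spherical harmonic of degree $l\geq1$, for finitely many $l$.

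On the maps $\phi Y$, by $O(5)$-invariance, the quadratic form $F''(DU_*)$ involves the angular derivatives of $\phi$ only through a multiple of $|\nabla_\theta\phi|^2$. By (\ref{roots}) with $\nu=8$, the compression on degree $l$ is therefore the scalar
$$a(\lambda+1)(\lambda+3)-a'l(l+4),$$
where $a'\to\infty$ as $t_2\to\infty$. So the limiting roots are $0$, $-4$ and $-2\pm\sqrt{1+a'l(l+4)/a}$. For large $t_2$, any sum of two of them is $0$, $-4$, $-8$, or large in modulus. Hence $\Psi\not\equiv0$.
\end{proof}

\subsection{Homogeneous solutions close to the cylinder}

We look for equivariant solutions of (\ref{model}) which are homogeneous of degree one. For $z>0$, $\alpha$ and $\beta$ are then functions of $\sigma=s/z$. Let $q=\sigma^2$, and let a dot denote $d/d\log\sigma$. Equation (\ref{red}) becomes
\begin{equation}\label{ode}
\dot\beta=\alpha-\beta,\qquad(\hat F_{\alpha\alpha}+q)\dot\alpha=\hat F_\beta-5\hat F_\alpha-\hat F_{\alpha\beta}(\alpha-\beta),\qquad\dot q=2q .
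\end{equation}
In the variable $y=z/s$, with a prime for $d/dy$, it reads
\begin{equation}\label{odey}
(1+y^2\hat F_{\alpha\alpha})\beta''=\hat F_\beta-5\hat F_\alpha+y\hat F_{\alpha\beta}\beta',\qquad\alpha=\beta-y\beta' .
\end{equation}
This equation is regular at $y=0$ and invariant under $y\mapsto-y$. Note that $\partial_zU=\beta'Y$.

The polynomial $Q(x)=s^2Y$ solves $\dv(F''(0)DQ)=0$, because the left hand side is an invariant element of $\Sigma$. It follows that the linearization of (\ref{ode}) at the origin has the eigenvalues $1$ and $-7$ in $(\alpha,\beta)$, and $2$ in $q$.

On the unstable manifold there is, for each $A>0$, a unique solution with $(\alpha,\beta)\sim(2A\sigma,A\sigma)$ as $\sigma\to0$. It depends smoothly on $A$ and $F$, and analytically along finite dimensional affine families of analytic integrands. The corresponding map $U$ is ${\cal C}^1$ across the half-axis $\{x=0,\ z>0\}$. So it is a weak solution there, and it is smooth by elliptic regularity. Whenever the solution reaches $y=0$, we put
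$$E(A,F)=\beta'(0).$$
If $E(A,F)=0$, the even extension of $U$ is a smooth solution in $\R^7\setminus\{0\}$.

The linearization of (\ref{odey}) at the constant $h$ is
\begin{equation}\label{liny}
\big((1+ay^2)^{-5/2}b'\big)'+\nu a(1+ay^2)^{-7/2}b=0 .
\end{equation}
Let $\gamma$ be the smaller root of (\ref{roots}), and let $b$ be the solution with $b\sim y^\gamma$ at $+\infty$. For $\nu=8$ it is $b_0=y^2-\frac1{4a}$. The Wronskian identity gives
$$b'(0)=-4a^2(\nu-8)\int_0^\infty(1+ay^2)^{-7/2}\,b\,b_0\,dy .$$
So $-b'(0)$ has the sign of $\nu-8$ when $\nu$ is near $8$.

\begin{prop}\label{propshoot}
There are a neighbourhood ${\cal N}$ of $F_{\tau_0}$ and a number $A_0$ such that, for $F\in{\cal N}$ and $A\geq A_0$, the solution exists for all $y\geq0$, and $\alpha$, $\beta$ are positive and uniformly bounded.

Let $F_j\to F$ in ${\cal N}$ and $A_j\to\infty$, and put $h_j=h(F_j)$. Then there are $\varepsilon_j>0$ tending to $0$ such that
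\begin{equation}\label{conv}
\frac{h_j-\beta_j}{\varepsilon_j}\to b\ \hbox{ in }{\cal C}^2_{loc}[0,\infty),\qquad|\alpha_j-h_j|+|\beta_j-h_j|\leq C\varepsilon_jy^{5/2}\ \hbox{ for }y\geq1 .
\end{equation}
In particular, if $\nu(F)\neq8$, then $E(A,F)$ has the sign of $\nu(F)-8$ for large $A$.
\end{prop}

\begin{proof}
Use the time $t=\log(A\sigma)$, so that $q=A^{-2}e^{2t}$. As $A\to\infty$, the orbit converges, on every interval $(-\infty,t_1]$, to the unstable orbit of the origin in the plane $q=0$. This orbit describes a solution $U_0(x)$ of $\dv F'(DU_0)=0$ which is smooth at $0$, with $t=\log s$.

We first study this orbit for $F=F_{\tau_0}$. If $\tilde U$ is a different equivariant Lipschitz solution in $B_R\subset\R^6$, uniform convexity and integration by parts give
\begin{equation}\label{mono}
0<\int_{B_R}|DU_0-D\tilde U|^2\leq CR^6\,\big(\hat F_\alpha(\alpha,\beta)-\hat F_\alpha(\tilde\alpha,\tilde\beta)\big)(\beta-\tilde\beta)\Big|_{s=R}.
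\end{equation}
Taking for $\tilde U$ the dilations of $U_0$ shows that $\beta$ is injective. So it is increasing, and $\alpha\geq\beta>0$. Taking $\tilde U=sY$ gives $\beta<1$ and $\hat F_\alpha(\alpha,\beta)<\hat F_\alpha(1,1)$, so $\alpha$ is bounded. The orbit is therefore global and converges to an equilibrium. By Proposition \ref{propfam} this equilibrium is $(1,1)$.

The eigenvalues there are $-2$ and $-4$. Convergence at the rate $s^{-4}$ would contradict (\ref{mono}) as $R\to\infty$. (This is the analogue of the slow decay for strictly minimizing cones in \cite{HS}.) So the orbit arrives along the eigendirection of $-2$.

For $F$ near $F_{\tau_0}$, introduce $e=h-\beta$ and $\ell=\dot e/e$. In the variables $(e,\ell,q)$ the system (\ref{ode}) is smooth up to $e=0$. On $e=q=0$ it reduces to $\dot\ell=-(\ell^2+6\ell+\nu)$. The equilibrium $(0,-\gamma,0)$ is hyperbolic. Its stable manifold lies in $q=0$ and has dimension two. Its unstable manifold lies in $e=0$ and is given by $\ell=-yb'/b$.

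Choose ${\cal N}$ so that $|\gamma-2|<1/4$, and consider the box
$$0\leq e\leq e_0,\qquad|\ell+\gamma|\leq\tfrac14,\qquad0\leq q\leq y_0^{-2}.$$
If $e_0$ is small and $y_0$ is large, orbits can leave it only through the face $q=y_0^{-2}$. For ${\cal N}$ small and $A_0$ large, our orbit is in the box at a fixed time $t_1$, with $e\geq c>0$. It then stays there until $y=y_0$.

As $A_j\to\infty$, the time spent in the box tends to infinity. So the exit point converges to that of the unstable manifold. Put $\varepsilon_j=e_j(y_0)/b(y_0)$. Then $\varepsilon_j\to0$, and the Cauchy data of $e_j/\varepsilon_j$ at $y_0$ converge to those of $b$. The continuation to $y=0$ and the first part of (\ref{conv}) follow from (\ref{odey}).

In the box we have $|\ell|\leq5/2$, which gives the second part of (\ref{conv}) for $t\geq t_1$. In particular $\varepsilon_jy^{5/2}$ is bounded below at $t_1$. So the estimate also holds for $t\leq t_1$, where $\alpha$ and $\beta$ are bounded. Finally, $\alpha$ and $\beta$ are positive because they are so on the limiting orbit, with $\alpha\sim2\beta$ at the origin.
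\end{proof}

\begin{lemme}\label{lemctrl}
Let $F\in{\cal N}$ and $A\geq A_0$ satisfy $E=\partial_AE=0$. Then $\frac d{dt}E(A,F+tG)|_{t=0}\neq0$ for some $G\in{\cal V}$ which vanishes near the range of $DU_*$. The same inequality holds for some $G\in{\cal V}_+$.
\end{lemme}

\begin{proof}
The map $\partial_AU$ is a nonzero even equivariant solution of ${\cal L}V=0$, homogeneous of degree one. In this symmetry class the operator on the sphere has index zero. So there is a nonzero smooth even equivariant $\psi$ on $S^6$ which is orthogonal to its range. Extend $\psi$ with homogeneity $-6$. Then ${\cal L}\psi=0$.

On $z=1$, the amplitude of $\psi$ solves a differential equation in $s$ with a regular singular point at $0$, whose indicial roots are $2$ and $-6$. Hence
$$\psi(x,1)=BQ(x)+O(|x|^3)\ \hbox{ with }B\neq0,\qquad U(x,1)=AQ(x)+O(|x|^3).$$

Suppose that the derivative of $E$ in the direction $G$ vanishes. Then $\partial_tU$ extends to a smooth even solution of ${\cal L}V=-\dv_xG'(D_xU)$. So $\psi\cdot\dv_xG'(D_xU)$ has integral zero on $S^6$. This function is even and homogeneous of degree $-7$, so it also has integral zero on the hyperplane $z=1$. Integrating by parts,
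$$I(G):=\int_{\R^6}G'(D_xU)\cdot D_x\psi\,(x,1)\,dx=0 .$$

Take $f\geq0$ smooth with compact support and $f(0)>0$, and let $G_\varepsilon=\langle f(\cdot/\varepsilon)\rangle$. Since $\alpha,\beta>0$, we have $|D_xU(x,1)v|\geq c\min(|x|,1)$ for unit vectors $v$. So the integrand of $I(G_\varepsilon)$ is supported in $|x|\leq C\varepsilon$. Rescaling, and using that $DQ$ is linear,
$$\varepsilon^{-6}I(G_\varepsilon)\to\frac BA\int x\cdot\nabla\big[\langle f\rangle(A\,DQ)\big]\,dx=-\frac{6B}A\int\langle f\rangle(A\,DQ)\,dx\neq0 .$$
For small $\varepsilon$, $G_\varepsilon$ vanishes near the range of $DU_*$. This proves the first assertion. Since $I$ is linear and continuous, it cannot vanish on all of ${\cal V}_+$, which proves the second.
\end{proof}

\subsection{Proofs of (C2) and (C3)}

Fix $F^\sharp=F[G^\sharp]\in{\cal N}$ as in Proposition \ref{propcyl}.

\medskip
{\em Step 1. There are a neighbourhood ${\cal N}'\subset{\cal N}$ of $F^\sharp$ and $A_1\geq A_0$ with the following property. If $F\in{\cal N}'$, $A\geq A_1$ and $E(A,F)=0$, then (C1) and (C3) hold, and ${\cal L}$ has no nonzero even transverse solution $|X|^\lambda w$ with $\re\lambda=1$.}

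Property (C1) has been proved. For the rest, consider sequences $F_j\to F^\sharp$ and $A_j\to\infty$ with $E(A_j,F_j)=0$. Up to a positive constant, the integral in (C3) is
$$\int_0^\infty y\,\beta_j'\beta_j''\,(1+y^2)^{-7/2}\,dy .$$
By (\ref{conv}) and (\ref{odey}), $|\beta_j'|\leq C\varepsilon_jy^{3/2}$ and $|\beta_j''|\leq C\varepsilon_jy^{1/2}$ for $y\geq1$. Also $b=b_0$, since $\nu(F^\sharp)=8$. By dominated convergence, the integral divided by $\varepsilon_j^2$ tends to $\int_0^\infty4y^2(1+y^2)^{-7/2}dy>0$. This gives (C3) for large $j$.

Suppose that there are even transverse solutions $|X|^{\lambda_j}w_j$ with $\re\lambda_j=1$ and $\|w_j\|_{L^2}=1$. The coefficients of the operators converge boundedly, for $x\neq0$, to those of ${\cal L}_*+\partial_z^2$. By (\ref{cacc}), a subsequence converges to a nonzero weak solution $V\in H^1_{loc}(\R^7)$ of ${\cal L}_*V+\partial_z^2V=0$. It is even, transverse, and homogeneous of some degree $\lambda$ with $\re\lambda=1$.

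The limiting coefficients do not depend on $z$. So every $\partial_z^iV$ is a weak solution in $H^1_{loc}$, homogeneous of degree $\lambda-i$. It must vanish for large $i$, and $V$ is an even polynomial in $z$. Its leading coefficient is a nonzero transverse solution for ${\cal L}_*$ in $H^1_{loc}(\R^6)$, homogeneous of degree $\lambda-2i$ for some $i\geq0$. Membership of $H^1_{loc}(\R^6)$ forces $1-2i>-2$. So the real part of this degree is $\pm1$, which contradicts Proposition \ref{propcyl}.

\medskip
{\em Step 2. There are $F\in{\cal N}'\cap{\cal K}$ and $A\geq A_1$ with $E(A,F)=0$ and $\partial_AE(A,F)\neq0$.}

If $(A_1,F^\sharp)$ has this property, we are done. Otherwise, the function $G\mapsto E(A_1,F[G^\sharp+G])$ is not identically zero near $0$. This is clear if $E(A_1,F^\sharp)\neq0$. If $E=\partial_AE=0$ there, it follows from the first assertion of Lemma \ref{lemctrl}, because that perturbation does not change $\nu$.

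By Lemma \ref{lempos}, we find an analytic $F\in{\cal N}'\cap{\cal K}$ with $\nu(F)=8$ and $E(A_1,F)\neq0$. Now change $\tau$ slightly, so that $E(A_1,F)$ keeps its sign and $\nu(F)-8$ takes the opposite sign. By Proposition \ref{propshoot}, the analytic function $E(\cdot,F)$ changes sign at some $A_2>A_1$.

If $\partial_AE(A_2,F)\neq0$, we are done. If not, take $G\in{\cal V}_+$ from Lemma \ref{lemctrl}. Near $(A_2,0)$, the zeros of $(A,t)\mapsto E(A,F+tG)$ form a graph $t=t(A)$, and $t(A)$ changes sign at $A_2$. So there are $A$ arbitrarily near $A_2$ with $t(A)>0$ and $t'(A)\neq0$. The pair $(A,F+t(A)G)$ has the required properties.

\medskip
{\em Step 3. For this pair, ${\cal L}$ has no nonzero even equivariant solution which is homogeneous of degree $\lambda$ with $\re\lambda=1$.}

Let $\phi(s,z)Y$ be such a solution. In the half-plane $s>0$, the linearization of (\ref{red}) has the form
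$$\dv(s^5{\cal A}\nabla\phi)=s^5\omega\phi,\qquad{\cal A}={\rm diag}(\hat F_{\alpha\alpha},1),$$
where $\omega$ is real and $|\omega|\leq Cs^{-2}$.

Put $\rho=(s^2/\hat F_{\alpha\alpha}+z^2)^{-1}$. The form $\rho\,(s\,ds/\hat F_{\alpha\alpha}+z\,dz)$ is invariant under dilations and takes the value $1$ on the radial field $(s,z)$. So it equals $d\log R$ for a positive function $R$, homogeneous of degree one, and ${\cal A}\nabla\log R=\rho\,(s,z)$.

Write $\phi=R^\lambda\phi_0$, with $\phi_0$ homogeneous of degree $0$. Then ${\cal A}\nabla R\cdot\nabla\phi_0=0$, and the equation becomes
$$\dv(s^5{\cal A}\nabla\phi_0)+\lambda(\lambda+5)s^5\rho\,\phi_0=s^5\omega\phi_0 .$$
Multiply by $\overline{\phi_0}\,\chi(R)$, where $\chi\geq0$ is nonzero with compact support in $(0,\infty)$, and integrate. We find that $\lambda(\lambda+5)$ is real. Since $\re\lambda=1$, this gives $\lambda=1$.

For $z>0$, the equivariant solutions of degree one which are regular on the axis are the multiples of $\partial_AU$. A nonzero multiple cannot be smooth and even, because $\partial_AE\neq0$. So $\phi=0$.

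\bigskip
{\bf Conclusion}

The integrand $F\in{\cal K}$ and the solution $U$ found in Step 2 satisfy (C1) and (C3) by Step 1. They satisfy (C2) by Steps 1 and 3, since every solution of ${\cal L}V=0$ is the sum of an equivariant solution and a transverse one. The claims are proved, and with them Theorems \ref{th1} and \ref{th2}.

\end{document}
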